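\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}\newcommand{\cM}{{\cal M}}\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}\newcommand{\cS}{{\cal S}}
\newcommand{\RR}{{\mathbb R}}\newcommand{\eps}{\varepsilon}
\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1:} {\it #2}\par\medskip}
\newcommand{\rmk}[1]{\par\smallskip\noindent{\bf Remark:} #1\hfill$\square$\par\smallskip}

\begin{document}

\title{Dense random graphs with a surplus of subgraphs are block models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Upper tail large deviations of subgraph densities in the dense Erd\H{o}s--R\'enyi graph are governed by a variational problem of Chatterjee and Varadhan. We prove that all its optimizers are step functions, i.e.\ stochastic block models with finitely many blocks, for every subgraph, every edge probability and every size of the deviation. The same holds for joint upper tails, and when the edge density is prescribed. This establishes the multipodality conjecture for edge--subgraph models in the whole region above the Erd\H{o}s--R\'enyi curve. The number of blocks is locally bounded, and the rate function and the entropy are piecewise analytic. For triangles and small edge probability we find a first-order transition inside the symmetry breaking region, at which the optimizer is not unique. The proofs treat the vertex types as coexisting phases of a lattice gas with an attractive self potential, and exploit that such phases are pointwise ordered.
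\end{abstract}

\noindent{\bf KEYWORDS:}

\noindent{\sl Random graphs}: upper tails, graphons, multipodal structure;

\noindent{\sl Nonlinear analysis}: monotone fixed point problems, analytic reduction;

\noindent{\sl Statistical mechanics}: phase coexistence, first-order transitions.

\section{INTRODUCTION}

A large random graph which is forced to contain too many triangles has to put them somewhere. It may raise its edge probability evenly, or it may give some of its vertices a special role. How many different roles are needed is a basic question about large deviations of random graphs. On the face of it the answer could be a continuum.

The question is posed in terms of {\it graphons}, the symmetric measurable functions $W:[0,1]^2\to[0,1]$. Fix finite simple graphs $H_1,\dots,H_k$, where $H_i$ has $v_i$ vertices and $e_i$ edges, and let $e_*=\max_i e_i$. We assume that each $H_i$ has a vertex of degree at least two; otherwise its density is just a power of the edge density. The edge density and the density of $H_i$ in $W$ are
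\[
\cE[W]=\iint W,\qquad t_i[W]=\int\prod_{ab\in H_i}W(x_a,x_b)\prod_a dx_a ,
\]
and $t=(t_1,\dots,t_k)$. With
\[
s(u)=-u\ln u-(1-u)\ln(1-u),\qquad I_p(u)=u\ln\frac up+(1-u)\ln\frac{1-u}{1-p},
\]
the entropy is $\cS[W]=\iint s(W)$ and the relative entropy is $\cI_p[W]=\iint I_p(W)$. When graphons at cut distance zero are identified they form a compact metric space, on which $\cE$ and $t$ are continuous \cite{Lov}, while $\cS$ and $-\cI_p$ are upper semicontinuous \cite{CV}.

Chatterjee and Varadhan \cite{CV} proved that $G(n,p)$ obeys a large deviation principle on this space, with speed $n^2$ and rate function $\frac12\cI_p$. The event $t\geq\tau$, understood componentwise, therefore leads to the problem
\begin{equation}
\varphi(p,\tau)=\min\{\cI_p[W]:\ t[W]\geq\tau\},\tag{G}
\end{equation}
with parameters in $\Theta_G=(0,1)^{1+k}$. Graphs with a prescribed number of edges \cite{RS13,DL} lead to
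\begin{equation}
\Sigma(\eps,\tau)=\max\{\cS[W]:\ \cE[W]=\eps,\ t[W]\geq\tau\}.\tag{M}
\end{equation}
Its parameter set $\Theta_M$ consists of those $(\eps,\tau)\in(0,1)^{1+k}$ for which some graphon of edge density $\eps$ satisfies all $k$ inequalities strictly. We call $W$ a {\it block model} with $m$ blocks, or {\it $m$-podal}, if $[0,1]$ splits into sets $C_1,\dots,C_m$ of positive measure such that $W$ equals a constant $w_{jl}$ a.e.\ on each $C_j\times C_l$.

For triangles it was found in \cite{CV} that the optimizers of (G) are constant for some parameters and non-constant for others. That paper asked what the non-constant optimizers are, and whether they are unique. Lubetzky and Zhao determined the region where the constant is optimal for every regular graph \cite{LZ15}, and the asymptotics of $\varphi$ as $p\to0$ for triangles \cite{LZ17}. The structure of the optimizers in the symmetry breaking region, and in particular whether they are block models, was left open; see also the survey \cite{Cha}.

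For $k=1$, problem (M) is usually studied with the constraint $t=\tau$. On the basis of numerical work, Kenyon, Radin, Ren and Sadun \cite{RRS,KRRSa} conjectured that the optimizers are always multipodal and that the parameter space decomposes into analytic phases. Multipodality is a theorem when the subgraph is a star \cite{KRRSa}, in which case an optimizer is a function of its degrees alone. For general subgraphs the optimizer is known to be bipodal just above the Erd\H{o}s--R\'enyi curve $\tau=\eps^{e_1}$, for all but finitely many $\eps$ \cite{KRRSb}. For triangles there are also results just below this curve \cite{NRS} and near the boundary of the attainable region \cite{RS24}. Apart from stars, the results known to us work near parameters at which the optimizer is explicit. Here we treat all of $\Theta_G$ and $\Theta_M$.

Our approach comes from the theory of fluids. Kiessling and Percus \cite{KP} study densities which solve $\eta=\wp'(\gamma-\alpha V*\eta)$ with an attractive kernel, $V<0$. The right-hand side is increasing in $\eta$. As a result their gas solution lies pointwise below every solution which coexists with it, so the two cannot contain the same amount of matter. This is the fact behind their proofs of first-order transitions. We apply it to the neighborhood of a single vertex. Each row $W_x=W(x,\cdot)$ of an optimizer turns out to be a globally stable state of a lattice gas whose attraction is supplied by $W$ itself. Different vertex types are thus coexisting phases of one fluid, and they are labeled by their amount of matter. Analyticity then leaves room for only finitely many labels.

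Three further ingredients have precedents. That the rows of an optimizer maximize a common functional is the ``worth'' principle of Radin and Sadun \cite{RS24}; we prove it with finite multipliers at every parameter point. Comparing maximizers through their pointwise minimum and maximum is the lattice argument of Topkis \cite{Top}. The use of analyticity against ordered arcs of fixed points is familiar from monotone dynamical systems \cite{JY}.

We do not determine the number of blocks, which for triangles is expected to be at most two. Nor do we treat lower tails, where the self potential is repulsive.

The argument proceeds in these steps.

$\bullet$ Section 2 introduces the pressure functional of a row.

$\bullet$ Section 3 orders its maximizers and bounds the multipliers.

$\bullet$ Section 4 shows that there are only finitely many maximizers.

$\bullet$ Section 5 shows that the rows of every optimizer are such maximizers.

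$\bullet$ Section 6 proves the block structure (Theorem 6.1) and the decomposition into analytic phases (Theorem 6.4).

$\bullet$ Section 7 proves the first-order transition and the non-uniqueness for triangles (Theorem 7.2).

\section{THERMODYNAMICS OF A SINGLE VERTEX}

Let $\cF\subset L^2[0,1]$ be the set of functions with values in $[0,1]$, and let $\cN[f]=\int f$. We think of $f\in\cF$ as the row of a new vertex attached to a graphon $W$. The copies of $H_i$ through this vertex are counted by
\[
T_i[f]=\frac12\sum_{v}\int\prod_{ab\in H_i,\ a,b\neq v}W(x_a,x_b)\ \prod_{a\sim v}f(x_a)\ \prod_{a\neq v}dx_a ,
\]
where $v$ runs over the vertices of $H_i$. Let $T_i'[f]$ denote the $L^2$ gradient. Then $0\leq T_i'[f]\leq e_i$ on $\cF$, and for bounded symmetric $Z$,
\begin{equation}\label{ident}
\int T_i[W_x]\,dx=\frac{v_i}2\,t_i[W],\qquad
\frac{d}{d\eta}\,t_i[W+\eta Z]\Big|_{\eta=0}=\iint T_i'[W_x](y)\,Z(x,y)\,dx\,dy .
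\end{equation}

Let $\lambda=(\gamma,\beta,W)$ with $\gamma\in\RR$ and $\beta\in[0,\infty)^k$, and write $|\beta|=\sum_i\beta_i$. Sorting terms by degree gives a finite sum
\[
T_\lambda[f]:=\sum_i\beta_iT_i[f]=\sum_{d\geq0}\int V_d(y_1,\dots,y_d)\,f(y_1)\cdots f(y_d)\,dy ,
\]
with bounded, symmetric, non-negative kernels $V_d$. We call $\lambda$ {\it admissible} if $W$ is bounded below by a positive constant. In that case either $\beta=0$, or
\begin{equation}\label{pos}
V_d\geq c>0\quad\mbox{for some } d\geq2 .
\end{equation}

\stm{Definition 2.1}{The pressure functional is
\[
\cP_\lambda[f]=\int\big(s(f)+\gamma f\big)+T_\lambda[f],
\]
and $\cM_\lambda$ is the set of its global maximizers in $\cF$. A graphon $W$ is a $(\gamma,\beta)$ equilibrium if $W_x\in\cM_{(\gamma,\beta,W)}$ for a.e.\ $x$.}

Let $\sigma(z)=1/(1+e^{-z})$, the inverse function of $-s'$.

\stm{Lemma 2.2}{Every $f\in\cM_\lambda$ solves
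\begin{equation}\label{fix}
f=F_\lambda(f):=\sigma\big(\gamma+T_\lambda'[f]\big).
\end{equation}
Hence $\sigma(\gamma)\leq f\leq\sigma(\gamma+e_*|\beta|)$. If $W$ is a $(\gamma,\beta)$ equilibrium, it obeys the same bounds, and $(\gamma,\beta,W)$ is admissible.}

{\it Proof of Lemma 2.2:} Put $Q[g]=\int\big(s(g)+(\gamma+T_\lambda'[f])g\big)$. For $g\in\cF$ and small $\eta>0$, the concavity of $s$ gives
\[
0\geq\cP_\lambda[f+\eta(g-f)]-\cP_\lambda[f]\geq\eta\,(Q[g]-Q[f])+O(\eta^2).
\]
So $f$ maximizes $Q$. Maximizing the integrand pointwise shows that the only maximizer of $Q$ is $F_\lambda(f)$. \QED

\rmk{For triangles $T_\lambda[f]=\frac32\beta\langle f,Wf\rangle$, with $W$ acting as an integral operator, and (\ref{fix}) reads $f=\sigma(\gamma+3\beta Wf)$. This is the equation of \cite{KP} for the container $[0,1]$ and the lattice gas pressure $\wp(\gamma)=\ln(1+e^\gamma)$, with $3\beta W$ in place of $-\alpha V$.}

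\section{ORDERING THE COEXISTING ROWS}

\stm{Proposition 3.1}{Let $\lambda$ be admissible and let $f\neq g$ belong to $\cM_\lambda$. Then $f<g$ a.e.\ or $g<f$ a.e. In particular, $\cN$ is injective on $\cM_\lambda$.}

{\it Proof of Proposition 3.1:} If $\beta=0$, then (\ref{fix}) has only one solution. So assume (\ref{pos}). For non-negative numbers,
\[
\prod_j\max(a_j,b_j)+\prod_j\min(a_j,b_j)\geq\prod_ja_j+\prod_jb_j .
\]
Indeed, with $J=\{j:a_j\geq b_j\}$, the two sides differ by
$(\prod_Ja_j-\prod_Jb_j)(\prod_{J^c}b_j-\prod_{J^c}a_j)\geq0$.
Since all $V_d$ are non-negative, it follows that
\[
\cP_\lambda[\max(f,g)]+\cP_\lambda[\min(f,g)]\geq\cP_\lambda[f]+\cP_\lambda[g].
\]
Thus $h=\min(f,g)$ belongs to $\cM_\lambda$. Exchanging $f$ and $g$ if necessary, we have $h\neq f$. By (\ref{pos}),
\[
T_\lambda'[f]-T_\lambda'[h]\geq c\,\big(\cN[f]^{d-1}-\cN[h]^{d-1}\big)>0 ,
\]
so (\ref{fix}) gives $h<f$ a.e. This means $g<f$ a.e. \QED

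The ordering has a quantitative consequence, which will supply the Lagrange multipliers for (M).

\stm{Proposition 3.2}{For each $s_0>0$ there is a finite $B_0(s_0)$ such that every $(\gamma,\beta)$ equilibrium with $\cS[W]\geq s_0$ satisfies $|\gamma|+|\beta|\leq B_0(s_0)$.}

{\it Proof of Proposition 3.2:} Choose $\kappa\in(0,\frac12)$ with $s(\kappa)\leq s_0/2$. Since $s\leq1$, the symmetric set $Y=\{\kappa\leq W\leq1-\kappa\}$ has measure at least $s_0/2$. Put
\[
A_x=\{y:\ (x,y)\in Y,\ \cN[W_y]\geq\cN[W_x]\}.
\]
By symmetry $\int|A_x|\,dx\geq|Y|/2$. So there is an $x$ such that $f=W_x$ is a maximizer and $A=A_x$ has measure at least $s_0/4$. Proposition 3.1 gives $W_y\geq f$ for a.e.\ $y\in A$. Therefore $W\geq\kappa$ a.e.\ on $A\times A$.

The second variation of $\cP_\lambda$ at $f$ in the direction $1_A$ is non-positive, which gives
\[
\sum_i\beta_i\,T_i''[f](1_A,1_A)\leq\int_A\frac1{f(1-f)}\leq\frac2\kappa .
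\]
In $T_i''$ keep only one vertex $v$ of degree at least two, and restrict all variables to $A$. This yields $T_i''[f](1_A,1_A)\geq\kappa^{e_i}|A|^{v_i-1}$, and so bounds each $\beta_i$. Finally, (\ref{fix}) on $A$ gives $|\gamma|\leq\ln(1/\kappa)+e_*|\beta|$. \QED

\section{ONLY FINITELY MANY ROWS COEXIST}

In this section $\lambda=(\gamma,\beta,W)$ is admissible; $W$ need not be an equilibrium. We write $\lambda_n\to\lambda$ if $\gamma_n\to\gamma$, $\beta_n\to\beta$, and $W_n\to W$ a.e. The kernels $V_d$ then stay uniformly bounded and converge in $L^2$. Hence
\begin{equation}\label{conv}
\|T_{\lambda_n}'[f]-T_\lambda'[f]\|_2\to0\quad\mbox{uniformly on bounded subsets of complex }L^2 .
\end{equation}

\stm{Lemma 4.1}{If $\lambda_n\to\lambda$ and $f_n\in\cM_{\lambda_n}$, then a subsequence of $(f_n)$ converges in $L^2$ to an element of $\cM_\lambda$. In particular, $\cM_\lambda$ is compact.}

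{\it Proof of Lemma 4.1:} Pass to a subsequence which converges weakly to some $f\in\cF$. Its tensor powers converge weakly as well, so $T_\lambda'[f_n]\to T_\lambda'[f]$ a.e.\ and boundedly. By (\ref{fix}) and (\ref{conv}), $f_n$ converges strongly, necessarily to $f$. Now pass to the limit in $\cP_{\lambda_n}[f_n]\geq\cP_{\lambda_n}[g]$ for each $g\in\cF$. \QED

Next we reduce (\ref{fix}), near a maximizer, to one scalar equation for the amount of matter.

\stm{Lemma 4.2}{Let $f_*\in\cM_\lambda$. On a complex disc about $z_*=\cN[f_*]$ there are holomorphic maps $z\mapsto f_z\in L^2$ and $z\mapsto a(z)\in{\mathbb C}$, real for real $z$, such that
\[
f_z-F_\lambda(f_z)=a(z)\,1,\qquad\cN[f_z]=z .
\]
Every solution $f$ of (\ref{fix}) in some $L^2$ neighborhood of $f_*$ equals $f_z$, where $z=\cN[f]$ is a zero of $a$. If $\lambda_n\to\lambda$, the same holds for $F_{\lambda_n}$ and large $n$, with a disc and a neighborhood independent of $n$, and the corresponding functions $a_n$ converge uniformly to $a$.}

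{\it Proof of Lemma 4.2:} Since the kernels are bounded, $T_\lambda'$ is a continuous polynomial map from $L^2$ to $L^\infty$. The function $\sigma$ is holomorphic, with bounded derivative, in the strip $|{\rm Im}\,z|<1$. So on a small complex $L^2$ ball about $f_*$ the maps $F_\lambda$ and $F_{\lambda_n}$ are holomorphic with values in $L^\infty$. By (\ref{conv}), $F_{\lambda_n}\to F_\lambda$ in $L^2$, uniformly on this ball. By Cauchy's estimates the derivatives converge uniformly on a smaller ball.

Put $\omega=f_*(1-f_*)$, which is bounded below by Lemma 2.2. The derivative of $F_\lambda$ at $f_*$ is $K=\omega\,T_\lambda''[f_*]$. It has a bounded non-negative integral kernel, and it is compact and self-adjoint on $L^2(dy/\omega)$. The second variation of $\cP_\lambda$ at $f_*$ gives
\[
T_\lambda''[f_*](\phi,\phi)\leq\int\phi^2/\omega
\]
for bounded real $\phi$, hence for all real $\phi\in L^2$. Applying this to $|\phi|$ shows that $\|K\|\leq1$ on $L^2(dy/\omega)$.

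Consider the map $G(f,a)=(f-F_\lambda(f)-a1,\ \cN[f])$. Its derivative at $(f_*,0)$ is a compact perturbation of the identity, so it is invertible once it is injective. Suppose that $\phi-K\phi=a1$ and $\cN[\phi]=0$.

If $\|K\|<1$, then $\phi=a\sum_{j\geq0}K^j1$. The sum is at least $1$, so $a=0$ and $\phi=0$.

If $\|K\|=1$, then $\beta\neq0$, and the kernel of $K$ is strictly positive by (\ref{pos}). By the Perron--Frobenius theorem for such operators \cite[Thm.~XIII.43]{ReSi}, $1$ is a simple eigenvalue with an eigenfunction $\xi>0$. Pairing with $\xi$ in $L^2(dy/\omega)$ gives $a=0$. Then $\phi$ is a multiple of $\xi$, and $\cN[\phi]=0$ forces $\phi=0$.

The holomorphic inverse function theorem now defines $(f_z,a(z))=G^{-1}(0,z)$. Local injectivity of $G$ gives reality and the statement about solutions. The maps $G_n$ built from $F_{\lambda_n}$ converge to $G$ in $C^1$ near $(f_*,0)$. So for large $n$ they are injective on a common neighborhood, and their inverses are defined on a common ball and converge there uniformly. \QED

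\stm{Proposition 4.3}{(a) The set $\cM_\lambda$ is finite. (b) If $\lambda_n\to\lambda$, then $\limsup_n\#\cM_{\lambda_n}<\infty$.}

{\it Proof of Proposition 4.3:} By Proposition 3.1 and Lemma 4.1, $\cN$ maps $\cM_\lambda$ homeomorphically onto a compact set $D\subset\RR$. Let $f_*\in\cM_\lambda$, with $z_*$ and $a$ as in Lemma 4.2.

If $a\not\equiv0$, then $z_*$ is an isolated zero of $a$. So $f_*$ is isolated in $\cM_\lambda$, and $z_*$ is isolated in $D$.

If $a\equiv0$, then $f_z=F_\lambda(f_z)$ for all real $z$ near $z_*$. This is a differentiable curve in $L^\infty$ whose values stay away from $0$ and $1$, and
\[
\frac d{dz}\cP_\lambda[f_z]=\int\big(s'(f_z)+\gamma+T_\lambda'[f_z]\big)\,\partial_zf_z=0 .
\]
So all these $f_z$ are maximizers, and $z_*$ is an interior point of $D$.

Thus every accumulation point of $D$ is an interior point. If $D$ were infinite it would have a smallest accumulation point, and that one cannot be interior. This proves (a).

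It follows that for each $f_*\in\cM_\lambda$ the function $a$ vanishes at $z_*$ to a finite order $\nu(f_*)$. By Hurwitz's theorem, $a_n$ has at most $\nu(f_*)$ zeros in a fixed small disc about $z_*$ when $n$ is large. So $F_{\lambda_n}$ has at most $\nu(f_*)$ fixed points in a fixed neighborhood of $f_*$. By Lemma 4.1 these neighborhoods cover $\cM_{\lambda_n}$ for large $n$. Hence $\#\cM_{\lambda_n}\leq\sum_{f_*}\nu(f_*)$. \QED

\rmk{Analyticity alone would allow a closed loop of maximizers, as happens when a continuous symmetry is broken. The ordering excludes this by placing $\cM_\lambda$ on a line.}

\section{LOCATING THE OPTIMIZERS AMONG THE EQUILIBRIA}

A priori an optimizer might take the values $0$ and $1$, or the constraints might degenerate at it. We therefore begin with a penalized problem. Let $\Delta_B=\{\beta\in[0,\infty)^k:|\beta|\leq B\}$ and
\[
\pi_B[W]=\max_{\beta\in\Delta_B}\beta\cdot(\tau-t[W]),\qquad
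\cJ_B[W]=\cS[W]+\gamma_0\,\cE[W]-\pi_B[W].
\]
The penalty $\pi_B$ is non-negative and vanishes exactly when $t[W]\geq\tau$.

In case (G) we set $\gamma_0=\ln\frac p{1-p}$, so that $\cS+\gamma_0\cE=-\cI_p-\ln(1-p)$, and we maximize $\cJ_B$ over all graphons. In case (M) we set $\gamma_0=0$ and maximize over the graphons with $\cE=\eps$. Maximizers exist by compactness and upper semicontinuity.

\stm{Lemma 5.1}{Every maximizer $W$ of $\cJ_B$ is a $(\gamma,\beta)$ equilibrium for some $\gamma\in\RR$ and $\beta\in\Delta_B$. Here $\gamma=\gamma_0$ in case (G), and $|\beta|=B$ if $\pi_B[W]>0$.}

{\it Proof of Lemma 5.1:} To $f\in\cF$ assign the vector
\[
X(f)=(X_S,X_E,X_t)=\Big(\int s(f)-\cS[W],\ \ \cN[f]-\cE[W],\ \ \big(T_i[f]-\tfrac{v_i}2t_i[W]\big)_{i}\Big).
\]
By (\ref{ident}), $\int X(W_x)\,dx=0$. Let $C\subset\RR^{2+k}$ be the convex hull of all $X(f)$. It is bounded.

Given a convex combination $X=\sum_j\theta_jX(f_j)$ and a small $\eta>0$, we add new vertices to $W$. Rescale $W$ to $[0,1-\eta]^2$ and divide $[1-\eta,1]$ into intervals of lengths $\eta\theta_j$. Join the $j$th interval to the old vertices by the rescaled $f_j$, and put no edges between new vertices. The resulting graphon $W^\eta$ satisfies
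\[
(\cS,\cE,t)[W^\eta]=(\cS,\cE,t)[W]+2\eta X+O(\eta^2),
\]
uniformly in the weights $\theta_j$. Let $\Delta^*$ be the face of $\Delta_B$ on which the maximum defining $\pi_B[W]$ is attained. If $\pi_B[W]>0$, then $|\beta|=B$ on $\Delta^*$. We obtain
\[
\cJ_B[W^\eta]=\cJ_B[W]+2\eta\,\ell(X)+o(\eta),\qquad
\ell(X)=\min_{\beta\in\Delta^*}\big(X_S+\gamma_0X_E+\beta\cdot X_t\big).
\]

In case (G) it follows that $\ell\leq0$ on $C$. The minimax theorem gives a single $\beta\in\Delta^*$ such that, with $\gamma=\gamma_0$,
\begin{equation}\label{sep}
X_S+\gamma X_E+\beta\cdot X_t\leq0\quad\mbox{for all }X\in C .
\end{equation}

In case (M), let $X\in C$ have $X_E=0$. The rows $f\equiv1$ and $f\equiv0$ have $X_E=1-\eps>0$ and $X_E=-\eps<0$. Fix $\zeta\in(0,1)$. For small $\eta$, the mixture $(1-\zeta)X+\zeta X(1)$ gives $\cE[W^\eta]>\eps$, while $(1-\zeta)X+\zeta X(0)$ gives $\cE[W^\eta]<\eps$. Some mixture between these two gives $\cE[W^\eta]=\eps$, and its vector is $X+O(\zeta)$. Letting $\eta\to0$ and then $\zeta\to0$, we find $\ell(X)\leq0$.

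By the minimax theorem there is a $\beta\in\Delta^*$ with $X_S+\beta\cdot X_t\leq0$ on $C\cap\{X_E=0\}$. The concave function
\[
y\mapsto\sup\{X_S+\beta\cdot X_t:\ X\in C,\ X_E=y\}
\]
has a supergradient $-\gamma$ at the interior point $y=0$ of its domain. This gives (\ref{sep}) again.

In both cases (\ref{sep}), applied to $X(f)$, says that $\cP_\lambda[f]\leq\int\cP_\lambda[W_x]\,dx$ for every $f\in\cF$, where $\lambda=(\gamma,\beta,W)$. Hence a.e.\ row is a maximizer. \QED

\stm{Proposition 5.2}{Let $R$ be a compact subset of $\Theta_G$ or of $\Theta_M$. There is a $B$ such that every optimizer with parameters in $R$ is a $(\gamma,\beta)$ equilibrium with $|\gamma|\leq B$ and $|\beta|\leq B$. In case (G), $\gamma=\ln\frac p{1-p}$. On $R$ the optimal value is Lipschitz in $\tau$.}

{\it Proof of Proposition 5.2:} We claim that for large $B$, uniformly on $R$, no maximizer $W$ of $\cJ_B$ pays a penalty. If one does, then it is an equilibrium with $|\beta|=B$ by Lemma 5.1.

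In case (G), Lemma 2.2 gives $W\geq p$, hence $T_i'[W_x]\geq p^{e_*}$, hence $W\geq\sigma(\gamma_0+Bp^{e_*})$. For large $B$ this implies $t[W]\geq\tau$, a contradiction.

In case (M) we first note that $\Sigma\geq s_0>0$ on $R$. Indeed, let $W_0$ be strictly feasible at $(\eps_0,\tau_0)$ and fix a small $\eta>0$. The graphons $(1-\eta)W_0+\eta c$, with constants $c$ near $\eps_0$, provide a competitor for all nearby parameters, and their entropy is at least $\eta s(c)$. Compactness of $R$ gives $s_0$. Now $\cS[W]\geq\cJ_B[W]\geq\Sigma\geq s_0$, so Proposition 3.2 is contradicted when $B>B_0(s_0)$.

By the claim, the maximum of $\cJ_B$ is attained under the constraint $t\geq\tau$. So {\it every} optimizer of the constrained problem maximizes $\cJ_B$, and Lemma 5.1 applies to it. The bound on $\gamma$ is clear in case (G), and it follows from Proposition 3.2 in case (M).

Finally, an optimizer for $\tau'$ pays a penalty of at most $B\max_i|\tau_i-\tau_i'|$ in the problem for $\tau$. This gives the Lipschitz bound. \QED

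\section{BLOCK STRUCTURE AND THE ANALYTIC PHASES}

\stm{Theorem 6.1}{Every optimizer of (G) with parameters in $\Theta_G$, and every optimizer of (M) with parameters in $\Theta_M$, is a block model. Its blocks can be numbered so that $w_{jl}$ is strictly increasing in $j$ and in $l$. Moreover, for each compact set $R$ of parameters there are $m<\infty$ and $\kappa>0$ such that all optimizers with parameters in $R$ have at most $m$ blocks and take values in $[\kappa,1-\kappa]$.}

{\it Proof of Theorem 6.1:} We first treat a single optimizer, and then obtain the uniform bound by compactness.

By Proposition 5.2 an optimizer $W$ is an equilibrium. By Propositions 4.3(a) and 3.1 there are functions $f_1<\dots<f_q$ such that the sets $C_j=\{x:W_x=f_j\}$ have positive measure and cover $[0,1]$ up to a null set. On $C_j\times C_l$ symmetry gives $W(x,y)=f_j(y)=f_l(x)$ a.e., so $W$ is constant there. The strict monotonicity of $w_{jl}$ is that of the $f_j$. The existence of $\kappa$ follows from Lemma 2.2 and Proposition 5.2.

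Suppose now that optimizers $W_n$ with parameters in $R$ have numbers of blocks tending to infinity. Rearrange the blocks into consecutive intervals, so that each $W_n$ is non-decreasing in both variables. These functions have uniformly bounded variation. Along a subsequence they therefore converge a.e.\ to a graphon $W\geq\kappa$, and their bounded multipliers converge too. So $\lambda_n\to\lambda$ with $\lambda$ admissible. Distinct blocks of $W_n$ give distinct elements of $\cM_{\lambda_n}$, which contradicts Proposition 4.3(b). \QED

\stm{Corollary 6.2}{Let $(p,\tau)\in\Theta_G$. There is an $m$ such that $G(n,p)$, conditioned on $t\geq\tau$, has a cut distance from the set of block models with at most $m$ blocks which tends to zero in probability.}

{\it Proof of Corollary 6.2:} Since $\varphi$ is continuous in $\tau$, the infimum of $\cI_p$ over the open set where all $t_i>\tau_i$ equals $\varphi(p,\tau)$. On the compact set of graphons with $t\geq\tau$ at distance at least $\eta>0$ from the optimizers, the infimum is strictly larger. The large deviation principle \cite{CV} shows that the conditional probability of the latter set tends to zero. Now use Theorem 6.1. \QED

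\stm{Corollary 6.3}{Let $k=1$ and $0<\eps<1$, and let $\tau_{\max}(\eps)$ be the maximum of $t$ at edge density $\eps$. For $\eps^{e_1}<\tau<\tau_{\max}(\eps)$, the maximizers of $\cS$ under the constraints $\cE=\eps$ and $t=\tau$ are exactly the optimizers of (M). In particular they are multipodal.}

{\it Proof of Corollary 6.3:} An optimizer of (M) is not constant, because $\tau>\eps^{e_1}$. If it had $t>\tau$, a small admixture of the constant $\eps$ would preserve the constraints and strictly raise the entropy. So it has $t=\tau$, and the two problems have the same value and the same optimizers. \QED

The uniform bound in Theorem 6.1 makes both problems locally finite dimensional. We combine it with analytic cell decomposition in the o-minimal structure $\RR_{\rm an}$ \cite{DM}. This says the following. Suppose a function is defined by a first-order formula built from polynomials and from analytic functions restricted to compact boxes. Then its domain is a finite disjoint union of connected analytic submanifolds, called cells, on each of which the function is analytic.

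\stm{Theorem 6.4}{Every compact box in $\Theta_G$, respectively $\Theta_M$, is a finite union of cells on each of which $\varphi$, respectively $\Sigma$, is real analytic. For $k=1$ and fixed $p$, the function $\tau\mapsto\varphi(p,\tau)$ is analytic at all but finitely many points of each compact subinterval of $(0,1)$.}

{\it Proof of Theorem 6.4:} Take $m$ and $\kappa$ from Theorem 6.1. On the box, the optimal value is unchanged if we optimize only over block sizes $c_1,\dots,c_m\geq0$ with sum $1$ and symmetric matrices $(w_{jl})\in[\kappa,1-\kappa]^{m\times m}$. In these variables the constraints are polynomial. The objective is analytic in a neighborhood of the compact range of the variables and parameters. So the optimal value is definable in $\RR_{\rm an}$, as is its restriction to a segment, and cell decomposition applies. \QED

\rmk{Two blocks do not always suffice. Day and Sarkar \cite{DS} found graphs $H_1$ and densities $\eps$ for which $\tau_{\max}(\eps)$ is attained by neither of the two monotone $\{0,1\}$-valued graphons with two blocks, the quasi-clique and the quasi-star. For such data the optimizers of (M) have at least three blocks when $\tau$ is near $\tau_{\max}(\eps)$.

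Indeed, otherwise a limit of optimizers with at most two blocks would attain $\tau_{\max}$ and have positive entropy. The proof of Proposition 5.2 uses only $\Sigma>0$, so some equilibrium would attain $\tau_{\max}$. Its values stay away from $0$ and $1$, and it maximizes $t$ at fixed $\cE$. By (\ref{ident}), $T_1'[W_x](y)$ is then constant, and by (\ref{fix}) so is $W$. But the quasi-clique has a larger $t$ than the constant.}

\section{TRIANGLES AND THE HUB $\leftrightarrow$ CLIQUE PHASE TRANSITION}

Now let $k=1$ and let $H_1$ be the triangle. We consider (G) with $\tau=(1+\delta)p^3$ and $\delta\in[1,8]$, and write $L=\ln(1/p)$. Lubetzky and Zhao \cite{LZ17} proved that for fixed $\delta>0$,
\begin{equation}\label{LZ}
g_p(\delta):=\frac{\varphi(p,(1+\delta)p^3)}{p^2L}\longrightarrow\min\big\{\tfrac23\delta,\ \delta^{2/3}\big\}\qquad(p\to0).
\end{equation}
(Their rate function is $\frac12\cI_p$.) By monotonicity in $\delta$ the convergence is uniform on $[1,8]$. The two expressions are the costs of planting a hub and a clique, and they cross at $\delta=27/8$.

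A corner in a limit need not be present before the limit is taken. We show that this one is, by finding a range of values which the multiplier avoids. Below, all error terms refer to $p\to0$ and are uniform in $\delta$ and in the optimizer.

\stm{Proposition 7.1}{Let $p$ be sufficiently small and $\delta\in[1,8]$. If an optimizer $W$ is a $(\ln\frac p{1-p},\beta)$ equilibrium, then $b:=\beta p/L$ does not lie in $[\frac12,\frac35]$.}

{\it Proof of Proposition 7.1:} We assume $b\leq\frac35$, i.e.\ $3\beta\leq1.8L/p$. We show first that no vertex has a large degree, then that the surplus triangles sit on few vertices, and conclude that $b\leq\frac49+o(1)$.

For $u\in[p,1]$ we have the elementary bounds
\begin{equation}\label{el}
I_p(u)\geq\frac{(u-p)^2}{2u},\qquad I_p(u)\geq uL-\ln2,\qquad I_p(u)\geq u\Big(\ln\frac up-1\Big).
\end{equation}
We have $t[W]=\tau$, since otherwise an admixture of the constant $p$ would lower the cost. By (\ref{LZ}),
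\begin{equation}\label{cost}
\cI_p[W]\leq\big(\tfrac23\delta+o(1)\big)p^2L\leq6p^2L .
\end{equation}
By Lemma 2.2, $U=W-p\geq0$. Put $u(x)=\cN[U_x]$ and $\bar u=\int u$. Jensen's inequality and the first bound in (\ref{el}) give $\bar u=O(p^{3/2}L^{1/2})$.

Almost every row minimizes $\Phi[f]=2\int I_p(f)-3\beta\langle f,Wf\rangle$, which is $-2\cP_\lambda[f]$ up to a constant. Let $\mu$ be the minimum. Averaging over the rows, and testing with $f\equiv p$, we find
\begin{equation}\label{mu}
-27\beta p^3\leq2\cI_p[W]-3\beta\tau=\mu\leq0 .
\end{equation}

Let $f$ be a minimizing row and $d=\cN[f]$. By (\ref{mu}) and Jensen's inequality,
\begin{equation}\label{row}
2I_p(d)\leq1.8\,(L/p)\,\langle f,Wf\rangle .
\end{equation}
Since $\langle f,Wf\rangle\leq pd^2+\bar u$, the right-hand side is at most $1.8Ld^2+O(p^{1/2}L^{3/2})$. The second bound in (\ref{el}), with $d^2\leq d$, now gives $dL\leq7$. The third bound then gives
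\[
d\,\big(2\ln(d/p)-15\big)\leq O(p^{1/2}L^{3/2}),
\]
so that $d\leq p^{1/3}$.

To improve this, note that $I_p(W)\geq WL/5$ on the set where $W>p^{3/4}$. By (\ref{cost}), the integral of $W$ over this set is at most $30p^2$. Hence $\langle f,Wf\rangle\leq p^{3/4}d^2+30p^2$. Insert this into (\ref{row}) and use $1.8Lp^{-1/4}d\leq1$. We obtain $d\,(2\ln(d/p)-3)\leq54pL$, and therefore
\begin{equation}\label{deg}
\cN[W_x]\leq54pL\quad\mbox{for a.e. }x .
\end{equation}

In the expansion $t[W]=p^3+3p^2\bar u+3p\int u^2+t[U]$ the two middle terms are $o(p^3)$, because $\int u^2\leq54pL\bar u$. Thus
\begin{equation}\label{tU}
\int\langle U_x,UU_x\rangle\,dx=t[U]=(\delta-o(1))\,p^3 .
\end{equation}
Let $A=\{x:u(x)>p/L\}$, so that $|A|\leq\bar uL/p=o(1)$. For $x\notin A$, (\ref{deg}) gives
\[
(WW_x)(y)\leq p\,\cN[W_y]+u(x)\leq54p^2L+p/L .
\]
So $3\beta WW_x\leq2$, and (\ref{fix}) yields $W_x\leq e^2p$. Hence $\langle U_x,UU_x\rangle\leq e^4p^2\bar u=o(p^3)$ for a.e.\ $x\notin A$. Together with (\ref{tU}) this gives
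\[
\int_A\langle W_x,WW_x\rangle\,dx\geq(\delta-o(1))\,p^3 .
\]

Finally, integrate $\Phi[W_x]=\mu$ over $A$. By (\ref{mu}),
\[
3\beta\,(\delta-o(1))\,p^3\leq2\cI_p[W]+27\beta p^3|A| .
\]
With (\ref{cost}) and $|A|=o(1)$ this is $b\leq\frac49+o(1)$. \QED

\stm{Theorem 7.2}{For every sufficiently small $p$ there is a $\tau_p=(1+\delta_p)p^3$, with $\delta_p\to27/8$ as $p\to0$, at which $\tau\mapsto\varphi(p,\tau)$ is not differentiable. Its slope exceeds $3L/(5p)$ immediately to the left of $\tau_p$ and is less than $L/(2p)$ immediately to the right. At $\tau_p$ problem (G) has at least two optimizers at positive cut distance from each other. Both are non-constant block models.}

{\it Proof of Theorem 7.2:} We first identify the slope with the multiplier. Let $W$ be an optimizer at a point where $\partial_\tau\varphi$ exists, and let $\beta$ be given by Proposition 5.2. For small $|\eta|$ the function $W+\eta$ is a graphon, and $\varphi(p,t[W+\eta])\leq\cI_p[W+\eta]$, with equality at $\eta=0$. Equation (\ref{fix}) reads $I_p'(W_x)=3\beta WW_x$, and integrating it gives
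\begin{equation}\label{beta}
\iint I_p'(W)=3\beta\int\cN[W_x]^2\,dx .
\end{equation}
Differentiating at $\eta=0$ and using (\ref{beta}), we get $\partial_\tau\varphi=\beta$. Equivalently, $g_p'=b$.

By Proposition 5.2 and Theorem 6.4, $g_p$ is continuous on $[1,8]$ and analytic off a finite set. By Proposition 7.1, each interval between consecutive exceptional points is either {\it steep}, with $g_p'>\frac35$ throughout, or {\it shallow}, with $g_p'<\frac12$ throughout.

Fix $\zeta\in(0,1)$. By (\ref{LZ}), the mean slope of $g_p$ on $[\frac{27}8-\zeta,\frac{27}8]$ tends to $\frac23$. Its mean slope on $[\frac{27}8,\frac{27}8+\zeta]$ tends to a number below $\frac49$. So for small $p$ there is a point within $\zeta$ of $\frac{27}8$ which has a steep interval on its left and a shallow one on its right. Let $\delta_p$ be such a point closest to $\frac{27}8$. This proves the assertions about $\delta_p$ and the slope.

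Now keep $p$ fixed and let $\delta$ tend to $\delta_p$, once from each side. By Theorem 6.1 and Proposition 5.2, the block sizes, block values and multipliers of corresponding optimizers converge along subsequences. The two limits are optimizers at $\tau_p$, because $\varphi$ is continuous in $\tau$. They satisfy (\ref{beta}), one with $b\geq\frac35$ and the other with $b\leq\frac12$. Both integrals in (\ref{beta}) take equal values on graphons at cut distance zero, so the two limits are at positive distance.

Neither limit is constant. A feasible constant costs at least $I_p(2^{1/3}p)$, which by (\ref{el}) is at least a fixed multiple of $p$ and so exceeds the bound (\ref{cost}). \QED

\end{document}
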